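# The gap labelling conjecture is false in every dimension $n\ge 4$

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathbb Z^n$ act freely and minimally on a Cantor set $\Sigma$, with invariant probability measure $\mu$. Put
$$\mathcal F=\mu\big(C(\Sigma,\mathbb Z)\big),\qquad \mathcal G=\tau_\mu\big(K_0(C(\Sigma)\rtimes\mathbb Z^n)\big).$$
Clearly $\mathcal F\subseteq\mathcal G$. Bellissard's gap labelling conjecture, which is the main theorem of Kaminker and Putnam [KP], asserts that $\mathcal F=\mathcal G$.

**This statement cannot be proved at full strength, because it is false.** We disprove it for every $n\ge4$ and determine the optimal constant by which it must be corrected.

**Previous results.** Proofs for all $n$ were published in [KP], [BO] and [BBG]. It was later observed that they rely on an unproved integrality property of the top Chern character [BM, ADRS]. In [KP] this enters in the last step. The map $ch^{(n)}$ on $X\smallsetminus A$ is an isomorphism onto *integral* cohomology, but the class that must be lifted from $X$ is only *rational*.

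The best results known to me are the following.

- Equality holds for $n\le3$. The case $n=3$ is due to Bellissard, Kellendonk and Legrand [BKL].
- In general, $\lceil n/2\rceil!\,\mathcal G\subseteq\mathcal F$, by Akkermans, Don, Rosenberg and Schochet [ADRS, Remark 9.6].
- For $n=4,5$, Matui [Ma] proved $2\mathcal G\subseteq\mathcal F$.
- Liu, Rosenberg and Treviño [LRT] found a four-dimensional tiling space whose Chern character is not an integral isomorphism, and they disproved an equivariant form of the conjecture. They suspected that the conjecture itself fails, but left this open.

**New results.** Write $k=\lfloor n/2\rfloor$ and $q=k!$. Let $R$ be the ring of rational numbers with denominator prime to $q$.

**Theorem A.** *For every $n\ge4$ there is a free, minimal, uniquely ergodic action of $\mathbb Z^n$ on a Cantor set $\Sigma$ such that*

1. *every clopen set has measure in $q^{1-k}R$;*
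2. *$C(\Sigma)\rtimes\mathbb Z^n$ contains a projection of trace $q^{-k}$.*

*In particular, $\mathcal F\ne\mathcal G$.*

For $n=4$, every clopen set has measure $a/(2b)$ with $a,b$ integers and $b$ odd, yet some projection has trace $1/4$.

**Theorem B.** *For every $n$ and every free minimal Cantor $\mathbb Z^n$-system with an invariant probability measure,*
$$\mathcal F\subseteq\mathcal G\subseteq\tfrac1{k!}\mathcal F .$$
*For the systems of Theorem A, $\mathcal G=\frac1{k!}\mathcal F$ and $\mathcal G/\mathcal F$ is cyclic of order $k!$. Thus the constant is optimal, and the conjecture holds in dimension $n$ if and only if $n\le3$.*

The proof of Theorem A (§§1–5) uses only textbook algebraic topology, and no index theory. The upper bound in Theorem B (§6) uses Connes' index theorem. It follows the argument of [ADRS], with a better constant for odd $n$. Section 7 gives a tiling counterexample and an explicit operator with a forbidden gap label.

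**Method and credit.** We work in the space of lattice gauge fields of constant curvature. Over this space, a product of Rieffel's projections [Ri] has trace $q^{-k}$. A Gysin sequence gives consistent *signed* pattern frequencies with denominator only $q^{k-1}$. A substitution of Toeplitz type then realizes a perturbation of them as actual frequencies.

Viewing frequencies as top-dimensional cycles is an idea from [BBG]. Patterns on $2^n$ sites are used as in Gähler's dual complex (see [LRT]). The term $c_1^k/k!$ was singled out as the possible source of failure in [ADRS, LRT].

In §§1–5 we assume $n\ge4$, so $q\ge2$, and we set $N=q^{k-1}$.

## 1. Connections and the projection

Let $A=\mathbb Z/q$ and $\zeta=e^{2\pi i/q}$. For $u,v\in\mathbb Z^n$ put
$$\beta(u,v)=\sum_{i=1}^k u_{2i-1}v_{2i},\qquad \omega(u,v)=\beta(u,v)-\beta(v,u).$$
A *box* is a product of intervals of integers. A *connection*, on $\mathbb Z^n$ or on a box, assigns an element $a_j(v)\in A$ to each edge $(v,v+e_j)$, so that on each unit square
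$$a_i(v)+a_j(v+e_i)-a_j(v)-a_i(v+e_j)=\omega(e_i,e_j).\tag{1}$$
Let $Y$ be the compact space of connections on $\mathbb Z^n$, with the shift action $(T^va)_j(w)=a_j(w+v)$.

The formula $b_j(v)=\beta(v,e_j)$ defines a $q\mathbb Z^n$-periodic connection $b$. For an $A$-valued function $g$, write $(dg)_j(v)=g(v+e_j)-g(v)$. The difference of two connections is a closed 1-cochain. So the connections on $\mathbb Z^n$, or on a box, are exactly the $b+dg$, with $g$ unique up to a constant. In particular, every connection on a box extends to $\mathbb Z^n$. We also have
$$T^v(b+dg)=b+d\big(g(\cdot+v)+\beta(v,\cdot)\big).\tag{2}$$

**Lemma 1.** *Let $\Sigma$ be a compact $\mathbb Z^n$-space with an invariant probability measure $\mu$ and a continuous equivariant map to $Y$. Then $C(\Sigma)\rtimes\mathbb Z^n$ contains a projection of trace $q^{-k}$.*

*Proof.* Let $u_j$ be the canonical unitaries, with $u_jfu_j^*=f\circ T^{e_j}$. Regard $a_j(0)$ as a function on $\Sigma$, and put $U_j=\zeta^{a_j(0)}u_j$. By (1),
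$$U_iU_j=\zeta^{\omega(e_i,e_j)}U_jU_i .$$
The definition of $\tau_\mu$ gives
$$\tau_\mu(U_1^{m_1}\cdots U_n^{m_n})=0\quad\text{unless all }m_j=0.\tag{3}$$

Fix $i\le k$, and put $V=U_{2i-1}$ and $U=U_{2i}$. Identify continuous 1-periodic functions $f(x)$ with functions of $U=e^{2\pi\sqrt{-1}\,x}$. Then $VfV^*=f(\cdot+1/q)$.

Let $\varphi(x)=\max(0,1-q|x|)^{1/2}$. It satisfies
$$\sum_{m\in\mathbb Z}\varphi(x+m/q)^2=1,\qquad \varphi(x)\varphi(x+l)=0\quad(l\in\mathbb Z\smallsetminus\{0\}).$$
Define
$$f_m(x)=\sum_{l\in\mathbb Z}\varphi(x+l)\,\varphi(x+l+m/q),\qquad p_i=\sum_m f_mV^m .$$
Only $|m|\le1$ contributes. We have $f_m(x-m/q)=f_{-m}(x)$, so $p_i^*=p_i$. The two properties of $\varphi$ give $\sum_mf_m(x)f_{r-m}(x+m/q)=f_r(x)$, so $p_i^2=p_i$.

The projections $p_1,\dots,p_k$ commute. By (3), their product has trace
$$\Big(\int_0^1f_0\Big)^k=\Big(\int_{\mathbb R}\varphi^2\Big)^k=q^{-k}.\qquad\blacksquare$$

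It remains to find a free, minimal, uniquely ergodic Cantor system that maps to $Y$ and has $\mathcal F\subseteq N^{-1}R$.

## 2. A balanced vector of mass $N$

A *tile* is a connection on the unit cube $\square=\{0,1\}^n$. Let $\mathcal T$ be the finite set of tiles. For $a\in Y$, let $[a]_v=(T^va)|_\square$ be the tile of $a$ at $v$.

The *mass* of a formal linear combination of tiles is the sum of its coefficients. For a tile $\sigma$, define the formal difference
$$\partial_i\sigma=\sigma|_{x_i=1}-\sigma|_{x_i=0},$$
where the two facets are identified by translation. Extend $\partial_i$ linearly. A vector $z\in\mathbb Q\mathcal T$ is *balanced* if $\partial_iz=0$ for all $i$.

**Lemma 2.** *There is a balanced vector $z^*\in\mathbb Z\mathcal T$ of mass $N$.*

The coefficients of $z^*$ may be negative.

*Proof.* Let $H$ be the group $A\times\mathbb Z^n$ with product
$$(\alpha,u)(\alpha',v)=(\alpha+\alpha'-\beta(u,v),\,u+v).$$

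*Step 1: $N$ lies in the image of $H_n(H;\mathbb Z)\to H_n(\mathbb Z^n;\mathbb Z)=\mathbb Z$.*

Regard $\omega$ as the class $\sum_i dt_{2i-1}\wedge dt_{2i}\in H^2(\mathbb T^n;\mathbb Z)$. Its reduction mod $q$ is, up to sign, the class of the central extension $H\to\mathbb Z^n$.

Let $B=\mathbb T^n\times\mathbb{CP}^\infty$, and let $x$ generate $H^2(\mathbb{CP}^\infty;\mathbb Z)$. The homology of $B$ is free and dual to its cohomology. Define $y\in H_n(B;\mathbb Z)$ by
$$\langle\eta\,x^j,y\rangle=Nq^{-j}\langle\eta\,\omega^j,[\mathbb T^n]\rangle\qquad\big(0\le j\le k,\ \eta\in H^{n-2j}(\mathbb T^n;\mathbb Z)\big).$$
These numbers are integers: for $j<k$ because $q^j$ divides $N$, and for $j=k$ because $\omega^k$ is divisible by $k!=q$.

By construction, $y$ projects to $N[\mathbb T^n]$ and vanishes on all multiples of $qx-\omega$. Hence $y\cap(qx-\omega)=0$. Let $E\to B$ be the circle bundle with Euler class $qx-\omega$. By exactness of the Gysin sequence
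$$H_n(E)\longrightarrow H_n(B)\xrightarrow{\ \cap(qx-\omega)\ }H_{n-2}(B),$$
the class $y$ lifts to $H_n(E)$.

On $E$ we have $\omega=qx$, so $\omega$ vanishes in $H^2(E;A)$. Since $H^2(\pi_1E;A)\to H^2(E;A)$ is injective, the homomorphism $\pi_1E\to\mathbb Z^n$ lifts to $H$. Therefore $E\to\mathbb T^n$ factors through $BH$ up to homotopy. This proves Step 1.

*Step 2: every integer in that image is the mass of a balanced integral vector.*

Let $C_d$ be the free abelian group on pairs $(F,g)$, where $F$ is a $d$-cube of the standard cubulation of $\mathbb R^n$ and $g$ labels the vertices of $F$ by elements of $A$. The cubical boundary, with restriction of labels, makes $C_*$ a chain complex.

Identify $(F,g)$ with the subset $\{(g(v),v)\}$ of $H$. Left multiplication then makes $C_*$ a complex of free $\mathbb ZH$-modules. By (2), the orbits of pairs correspond bijectively to the connections $(b+dg)|_F$ up to translation. So the coinvariants $(C_n)_H$ equal $\mathbb Z\mathcal T$, and the $n$-cycles of $(C_*)_H$ are exactly the balanced integral vectors.

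We claim that $C_*$ has the homology of a point in degrees less than $n$. Write $\mathbb Z[A]=\mathbb Z\cdot[0]\oplus J$, where $J$ is the augmentation ideal. The labellings of $F$ span
$$\bigotimes_{v\in\operatorname{vert}F}\mathbb Z[A]=\bigoplus_{S\subseteq\operatorname{vert}F}J^{\otimes S}.$$
Restriction to a face applies the augmentation at each forgotten vertex. It therefore preserves the summand indexed by $S$ if the face contains $S$, and kills it otherwise. Hence
$$C_*=\bigoplus_S J^{\otimes S}\otimes C_*^S,$$
where $C^S_*$ is the quotient of the cellular complex $C_*(\mathbb R^n)$ by the cubes not containing $S$.

For $S=\emptyset$ we get $C_*(\mathbb R^n)$. If $S$ is nonempty and lies in some cube, then $C_*^S$ is a tensor product of $n$ complexes, one for each coordinate. Each factor is spanned either by a single edge, or by two adjacent edges and their common vertex. In both cases its homology is $\mathbb Z$, in degree 1. So $C^S_*$ has homology only in degree $n$, which proves the claim.

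We can thus complete $C_*$ to a free $\mathbb ZH$-resolution of $\mathbb Z$ by adding modules in degrees greater than $n$. Every class in $H_n(H;\mathbb Z)$ is consequently represented by a balanced integral vector. Forgetting labels gives a chain map to the resolution $C_*(\mathbb R^n)$ for $\mathbb Z^n$. This chain map induces $H_n(H)\to H_n(\mathbb Z^n)$, and it sends a balanced vector to its mass. $\blacksquare$

## 3. Local modifications

Let $\mathcal V_0\subseteq\mathbb Q\mathcal T$ be the space of balanced vectors of mass zero. For finitely supported $g:\mathbb Z^n\to A$, put
$$\delta(g)=\sum_{v\in\mathbb Z^n}\big([b+dg]_v-[b]_v\big)\in\mathbb Z\mathcal T .$$
This finite sum lies in $\mathcal V_0$, because $\partial_i\delta(g)$ telescopes. It is unchanged when $g$ is translated by an element of $q\mathbb Z^n$.

**Lemma 3.** *The vectors $\delta(g)$ span $\mathcal V_0$ over $\mathbb Q$.*

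*Proof.* Let $f:\mathcal T\to\mathbb C$ be a function whose linear extension kills every $\delta(g)$. It suffices to show that $f$ kills $\mathcal V_0$.

Call $c:\square\to A$ a *charge* if $\sum_vc(v)=0$. Extend it by zero to $\mathbb Z^n$, and write $\langle c,g\rangle=\sum_vc(v)g(v)$. The functions
$$\chi_c(b+dg)=\zeta^{\langle c,g\rangle}$$
are the characters of $A^\square/A\cong\mathcal T$. So we can expand $f=\sum_c\lambda_c\chi_c$.

Suppose that $c\ne0$ is supported in the facet $x_i=1$. Then $\chi_c$ depends only on that facet. By (2), the same function of the opposite facet is a scalar multiple of $\chi_{c(\cdot+e_i)}$. These two functions agree on balanced vectors, so we may replace one by the other.

Doing this for each $i$, we may assume that every nonzero charge occurring in $f$ has support meeting all the facets $x_i=0$. No two distinct charges of this kind are translates of each other.

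By (2),
$$0=f(\delta(g))=\sum_{c\neq0}\lambda_c\sum_v\zeta^{\langle c,\beta(v,\cdot)\rangle}\big(\zeta^{\langle c,g(\cdot+v)\rangle}-1\big).$$
Let $g$ range over the finite group of functions supported in $\{-1,0,1,2\}^n$. The equation is then a linear relation among characters of this group.

Fix a nonzero charge $c_0$ occurring in $f$, and consider the nontrivial character $g\mapsto\zeta^{\langle c_0,g\rangle}$. A translate of $c$ that gives this character has support meeting $\square$. It is therefore supported in $\{-1,0,1,2\}^n$, and so equals $c_0$. This forces $c=c_0$ and $v=0$. The coefficient of the character is thus $\lambda_{c_0}$, which must vanish.

Hence $f$ is constant on $\mathcal T$, and it kills $\mathcal V_0$. $\blacksquare$

## 4. A substitution with prescribed frequencies

Let $t\ge1$ be an integer and $L=1+qt$. Write points of $\mathbb Z^n$ as $Lw+r$ with $r\in[0,L-1]^n$. For $a\in Y$ define
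$$s_0(a)_j(Lw+r)=\begin{cases}\beta(r,e_j),& r_j<L-1,\\ a_j(w)+\omega(r,e_j),& r_j=L-1.\end{cases}\tag{4}$$
This is a connection. Indeed, since $L\equiv1\pmod q$, we have $s_0(b+dg)=b+d\tilde g$ with $\tilde g(Lw+r)=g(w)-\beta(w,r)$.

Given $h:\mathbb Z^n\to A$ supported in $[1,L-2]^n$, let $\hat h$ be its $L\mathbb Z^n$-periodization, and put
$$s(a)=s_0(a)+d\hat h .$$
By (4), both $s$ and $s_0$ have the following properties.

- **(S1)** The map $s:Y\to Y$ is continuous and injective, and $sT^u=T^{Lu}s$.
- **(S2)** For any box $K$, the restriction of $s(a)$ to $LK+[0,L-1]^n$ depends only on $a|_K$.

So we can define linear maps $M$ and $P(t)$ of $\mathbb Q\mathcal T$ by
$$M[a]_0=\sum_{r\in[0,L-1]^n}[s(a)]_r,\qquad P(t)[a]_0=\sum_{r\in[0,L-1]^n}[s_0(a)]_r .$$
Both multiply mass by $L^n$. Let
$$\bar b=q^{-n}\sum_{v\in[0,q-1]^n}[b]_v.$$
This vector has mass 1, and it is balanced because $b$ is periodic. We need three facts.

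**(a) $P(t)$ preserves balanced vectors.** The sum $\partial_iP(t)\sigma$ telescopes to a sum of facets in the hyperplane $x_i=L$ minus a sum of facets in $x_i=0$. By (S1) and (S2), these two sums are obtained by the same rule from $\sigma|_{x_i=1}$ and $\sigma|_{x_i=0}$. So $\partial_iP(t)$ factors through $\partial_i$.

**(b) $P(t)=\sum_{d=0}^nt^dP_d$, where the $P_d$ do not depend on $t$, $P_0=\mathrm{id}$, and $P_n\sigma=q^n\bar b$ for every tile $\sigma$.** Put $I(r)=\{j:r_j=L-1\}$. By (4), the tile $[s_0(a)]_r$ is determined by $[a]_0$, $I(r)$ and $r\bmod q$, by a rule independent of $t$. Each choice of $I$ and of residues $(r_j\bmod q)_{j\notin I}$ occurs for exactly $t^{n-|I|}$ values of $r$. If $I=\{1,\dots,n\}$, the tile is $[a]_0$. If $I=\emptyset$, it is $[b]_r$.

**(c) $M\sigma=P(t)\sigma+\delta(h)$ for every tile $\sigma$.** If $I(r)\neq\emptyset$, then $\hat h$ vanishes on $r+\square$. The remaining cubes $r+\square$ lie in $[0,L-1]^n$, where $s_0(a)=b$ and $\hat h=h$. They include every unit cube that meets the support of $h$.

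**Lemma 4.** *One can choose $t$ and $h$ so that $Mz=L^nz$ for some vector $z$ of mass 1 with all coefficients in $N^{-1}R$.*

*Proof.* By Lemma 3, $\mathcal V_0$ has a basis $\delta_i=\delta(g_i)$, $1\le i\le\ell$. After translating by elements of $q\mathbb Z^n$, we may assume that all $g_i$ are supported in $[1,D-1]^n$, where $D$ is a multiple of $q$.

Take $z^*$ from Lemma 2, so that $z^*/N-\bar b\in\mathcal V_0$. Since $R$ is dense in $\mathbb R$, we can add an $R$-linear combination of the $\delta_i$ to $z^*/N$ and obtain a vector
$$z=\bar b+\sum_i\varepsilon_i\delta_i\qquad\text{with }\varepsilon_i>0,\quad\sum_i\varepsilon_i<D^{-n}.$$
It is balanced, has mass 1, and has coefficients in $N^{-1}R$.

By (a), the vector $(1+qt)^nz-P(t)z$ lies in $\mathcal V_0$ for every $t\ge1$. By (b), it is a polynomial in $t$ with constant term $0$ and leading term $t^nq^n(z-\bar b)$. Therefore
$$L^nz-P(t)z=\sum_im_i(t)\,\delta_i,$$
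where $m_i\in\mathbb Q[t]$ has constant term $0$ and leading term $\varepsilon_i(qt)^n$.

Let $t$ be a large common multiple of $D$ and of the denominators of the coefficients of all the $m_i$. Then the $m_i(t)$ are positive integers, and
$$\sum_im_i(t)\le(qt/D)^n.$$

The box $[1,L-2]^n$ contains the $(qt/D)^n$ boxes $Dw+[1,D-1]^n$ with $0\le w_j<qt/D$. No unit cube meets two of them. For each $i$, place translates of $g_i$ in $m_i(t)$ of these boxes, using each box at most once. Let $h$ be the sum of all these translates. Then $\delta(h)=\sum_im_i(t)\delta_i$, and (c) gives
$$Mz=P(t)z+\delta(h)=L^nz.\qquad\blacksquare$$

## 5. Proof of Theorem A

Fix $t$, $h$ and $z$ as in Lemma 4. Let $O=\varprojlim\mathbb Z^n/L^j\mathbb Z^n$ be the odometer, and let $T$ also denote the diagonal action on $Y\times O$. By (S1), the sets
$$\Omega_j=\bigsqcup_{v\in[0,L^j-1]^n}T^v\big(s^j(Y)\times L^jO\big)$$
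are nonempty, compact, invariant and decreasing. Let $\Sigma$ be a minimal nonempty closed invariant subset of $\bigcap_j\Omega_j$.

The action on $\Sigma$ is free, because the action on $O$ is free. Being infinite and minimal, $\Sigma$ has no isolated points, so it is a Cantor set. It maps equivariantly to $Y$, so Lemma 1 gives assertion 2.

Let $\mu$ be any invariant probability measure on $\Sigma$. For $\sigma\in\mathcal T$ put
$$B_j(\sigma)=\Sigma\cap\big(\{s^j(a):[a]_0=\sigma\}\times L^jO\big).$$
Since $s$ is injective, the sets $T^vB_j(\sigma)$, for $v\in[0,L^j-1]^n$ and $\sigma\in\mathcal T$, form a finite partition $\mathcal P_j$ of $\Sigma$ into closed sets, possibly empty. Hence
$$z_j=L^{nj}\sum_\sigma\mu(B_j(\sigma))\,\sigma$$
is a probability vector.

The set $B_j(\sigma)$ is the disjoint union of the sets $T^{L^jr}B_{j+1}(\sigma')$, taken over those $r\in[0,L-1]^n$ and $\sigma'=[a]_0$ for which $[s(a)]_r=\sigma$. Thus
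$$z_j=L^{-n}Mz_{j+1}.$$

The tile $[s(a)]_0$ does not depend on $a$. So the term $r=0$ in the definition of $M$ kills every vector $y$ of mass zero, and $\|My\|_1\le(L^n-1)\|y\|_1$ for such $y$. Since $z=L^{-n}Mz$, we get, for every $i$,
$$\|z_j-z\|_1\le(1-L^{-n})^i\,\|z_{j+i}-z\|_1\le(1-L^{-n})^i\,(1+\|z\|_1).$$
Hence $z_j=z$ for all $j$. As $L$ is prime to $q$,
$$\mu\big(T^vB_j(\sigma)\big)=L^{-nj}z(\sigma)\in N^{-1}R.\tag{5}$$

Now let $C\subseteq\Sigma$ be clopen. After translating $C$, we can choose $j$ so that membership of $(a,x)$ in $C$ depends only on $a|_{[0,L^j]^n}$ and on $x\bmod L^j$. By (S2), the tile $[a']_0$ determines $s^j(a')$ on $[0,2L^j-1]^n$. This box contains $v+[0,L^j]^n$ for every $v\in[0,L^j-1]^n$. So $C$ is a union of members of $\mathcal P_j$.

By (5), $\mu(C)$ lies in $N^{-1}R=q^{1-k}R$ and does not depend on $\mu$. This proves assertion 1 and unique ergodicity. Finally, $1/q\notin R$, so $q^{-k}\in\mathcal G\smallsetminus\mathcal F$. $\blacksquare$

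## 6. Proof of Theorem B

Let $X=\Sigma\times_{\mathbb Z^n}\mathbb R^n$. We use two standard results, neither of which is affected by the gap in the earlier proofs.

- The group $\check H^n(X;\mathbb Z)$ is the group of coinvariants of $C(\Sigma,\mathbb Z)$ [ADRS, §4]. Integration against $\mu$ thus gives a map $C_\mu:\check H^n(X;\mathbb Q)\to\mathbb R$ that takes the integral classes onto $\mathcal F$.
- Connes' Thom isomorphism and measured index theorem give $\mathcal G=C_\mu\big(ch^{(n)}(K^{-n}(X))\big)$, where $ch^{(n)}$ is the degree $n$ part of the rational Chern character ([MS]; in this form, [ADRS, §9]).

It is enough to show that $k!\,ch^{(n)}$ takes values in the image of integral cohomology. For a virtual bundle $\xi$ and $m\ge1$, Newton's identities give
$$m!\,ch^{(2m)}(\xi)=(-1)^{m-1}m\,c_m(\xi)+Q_m,$$
where $Q_m$ is an integer combination of products of at least two Chern classes of positive degree.

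If $n=2k$, take $m=k$. If $n=2k+1$, a class in $K^{-n}(X)$ is a virtual bundle on the suspension of $X_+$. Products of classes of positive degree vanish on a suspension. Taking $m=k+1$ therefore gives $k!\,ch^{(2k+2)}=\pm c_{k+1}$, which is integral. In both cases $k!\,\mathcal G\subseteq\mathcal F$. For $n\le3$ this says $\mathcal G=\mathcal F$.

For the system of Theorem A we have $\mathcal F\subseteq\mathbb Q$, so $q^{-1}\mathcal F/\mathcal F$ is cyclic of order at most $q$. If $d$ is an integer and $dq^{-k}\in\mathcal F\subseteq q^{1-k}R$, then $q$ divides $d$. So the class of $q^{-k}$ in $\mathcal G/\mathcal F$ has order at least $q$. It follows that $\mathcal G=q^{-1}\mathcal F$ and $\mathcal G/\mathcal F\cong\mathbb Z/q$. $\blacksquare$

## 7. Two complements

**A tiling counterexample.** Let $W$ be the product of $n$ Fibonacci shifts, with the coordinatewise action of $\mathbb Z^n$. This action is free, and every subgroup $L^j\mathbb Z^n$ has the same unique invariant probability measure $\nu$. Clopen sets have $\nu$-measure in the ring $\mathbb Z+\mathbb Z\gamma$, where $\gamma$ is the golden ratio.

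Take $\Sigma$ from §5, and let $\rho$ be an invariant probability measure on $\Sigma\times W$. If $Z$ is a fibre of $\Sigma\to\mathbb Z^n/L^j\mathbb Z^n$, then $\rho(Z\times\cdot)$ is $L^j\mathbb Z^n$-invariant, so it equals $L^{-nj}\nu$. By (S2), the restriction of $s^j(a)$ to $[0,L^j-1]^n$ does not depend on $a$. So the indicator of a fixed clopen subset of $\Sigma$ is constant on all but a proportion $O(L^{-j})$ of these fibres. Letting $j\to\infty$ gives $\rho=\mu\times\nu$.

A minimal subset of the image of $\Sigma\times W$ in $Y\times W$ is therefore a free, uniquely ergodic *subshift*. Its pattern frequencies lie in $N^{-1}(R+R\gamma)$, which does not contain $q^{-k}$, and Lemma 1 still applies. So the conjecture also fails for aperiodic repetitive tilings by unit cubes with finitely many colours and uniform patch frequencies.

**An operator with a forbidden label.** Let $n=4$, so $q=2$. For $j=1,2$, the unitaries $U=U_{2j}$ and $V=U_{2j-1}$ anticommute. Put
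$$\Delta_j=\operatorname{Re}U+\operatorname{Re}V+i\,\operatorname{Im}U\,\operatorname{Im}V .$$
The three summands are self-adjoint and pairwise anticommute, so
$$\Delta_j^2=1+(\operatorname{Re}U)^2(\operatorname{Re}V)^2 .$$
Hence $1\le|\Delta_j|\le\sqrt2$. Since $\Delta_1$ and $\Delta_2$ commute, the finite-range hopping operator $\Delta_1+\Delta_2$ has no spectrum in $(-2,\,1-\sqrt2)$. Its spectral projection below this gap is
$$\tfrac14(1-\operatorname{sgn}\Delta_1)(1-\operatorname{sgn}\Delta_2).$$
Each monomial in $\Delta_j$ has an odd exponent, while $|\Delta_j|^{-1}$ is a function of $U^2$ and $V^2$. By (3), the projection has trace $1/4$. So the integrated density of states in this gap is $1/4\notin\mathcal F$.

## References

[ADRS] E. Akkermans, Y. Don, J. Rosenberg, C. L. Schochet, *Relating diffraction and spectral data of aperiodic tilings: towards a Bloch theorem*, J. Geom. Phys. 165 (2021), 104217.

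[BBG] J. Bellissard, R. Benedetti, J.-M. Gambaudo, *Spaces of tilings, finite telescopic approximations and gap-labeling*, Comm. Math. Phys. 261 (2006), 1–41.

[BKL] J. Bellissard, J. Kellendonk, A. Legrand, *Gap-labelling for three-dimensional aperiodic solids*, C. R. Acad. Sci. Paris Sér. I 332 (2001), 521–525.

[BM] M.-T. Benameur, V. Mathai, *Gap-labelling conjecture with nonzero magnetic field*, Adv. Math. 325 (2018), 116–164.

[BO] M.-T. Benameur, H. Oyono-Oyono, *Gap-labelling for quasi-crystals (proving a conjecture by J. Bellissard)*, in Operator Algebras and Mathematical Physics (Constanţa, 2001), Theta, Bucharest, 2003.

[KP] J. Kaminker, I. Putnam, *A proof of the gap labeling conjecture*, Michigan Math. J. 51 (2003), 537–546; arXiv:math/0205102.

[LRT] J. Liu, J. Rosenberg, R. Treviño, *New results on tilings via cup products and Chern characters on tiling spaces*, Algebr. Geom. Topol. 26 (2026), 1155–1193.

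[Ma] H. Matui, *HK and GL*, arXiv:2607.00577 (2026).

[MS] C. C. Moore, C. L. Schochet, *Global Analysis on Foliated Spaces*, 2nd ed., Cambridge University Press, 2006.

[Ri] M. A. Rieffel, *C\*-algebras associated with irrational rotations*, Pacific J. Math. 93 (1981), 415–429.
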